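# Quantitative Helly theorems with 2d sets: the optimal volume bound and the optimal diameter exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite family of convex sets in $\mathbb R^d$ has at most $2d$ members whose intersection has volume at most $(23\sqrt d)^d$ times that of the whole intersection. This is optimal up to the constant 23. For the diameter we obtain the factor $\sqrt d\,(\log d)^{O(1)}$ in place of $O(d^2)$. This proves a 1982 conjecture of Bárány, Katchalski and Pach up to a polylogarithmic factor. The same holds for the quantitative Steinitz conjecture.

## 1. Introduction

Let $v_d$ be the least number such that every finite family of convex sets in $\mathbb R^d$ has at most $2d$ members whose intersection has volume at most $v_d$ times that of the whole intersection. Define $\delta_d$ in the same way for the diameter of closed convex sets. Let $r_d$ be the largest number such that every set whose convex hull contains the unit ball $B$ has at most $2d$ points whose convex hull contains $r_dB$. In all three problems, $2d$ cannot be lowered.

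**Previous results.** Bárány, Katchalski and Pach [2] introduced these problems and conjectured that $\delta_d=O(\sqrt d)$.

- *Volume.* Naszódi [13] proved $(cd)^{d/2}\le v_d\le (Cd)^{2d}$. Brazitikos [4] improved the upper bound to $(Cd)^{3d/2}$; see also [1]. Ivanov [8] records this as the best known bound in September 2026. Friedland [7] obtained $(Cd)^{d/2}$ when $O(d)$ sets are allowed instead of $2d$.
- *Diameter.* The bounds $O(d^{11/2})$ [5] and $O(d^3)$ [9] were improved to $O(d^2)$ by Almendra-Hernández, Ambrus and Kendall [1].
- *Steinitz.* Ivanov and Naszódi [10] proved $1/(5d^2)\le r_d\le 2/\sqrt d$. The upper bound is conjectured to be of the right order. By polarity, their example also gives $\delta_d\ge c\sqrt d$.

**New results.** Throughout, $c,C>0$ are absolute constants.

**Theorem 1.** $v_d\le(23\sqrt d)^d$. Hence $v_d^{1/d}=\Theta(\sqrt d)$.

**Theorem 2.** Both $\delta_d$ and $1/r_d$ are at most $C\sqrt d\,\log^C(2d)$.

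Theorem 2 follows from an affine-invariant statement.

**Theorem 3.** Let $\mu$ be a probability measure with barycenter $0$ on a finite set $X\subset\mathbb R^d$. There is a probability measure $\nu$ with barycenter $0$, supported on at most $2d$ points of $X$, such that
$$\int|\langle p,x\rangle|\,d\mu(p)\le C\log^C(2d)\int|\langle p,x\rangle|\,d\nu(p)\qquad\text{for all }x.$$

Theorem 1 settles the volume problem up to the constant in the base. Theorem 2 determines the exponent of $d$ in the other two problems. It does not prove the conjectured logarithm-free bounds, and our power of the logarithm is very large.

**Method.** Our farthest-point selections are in the spirit of the approach of Blum, Har-Peled and Raichel [3] to sparse approximation of convex hulls. They repeatedly select the point farthest from the hull of the earlier choices, and certify progress against a comparison solution. They also use the fact that convex combinations can be sparsified at a cost independent of the dimension.

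For Theorem 1 we run a farthest-point selection in the polar body, with John's decomposition as the comparison solution. With a fixed center of polarity, this is the Dvoretzky–Rogers selection used in [13]. The new step is to move the center after every choice. For Theorem 3 we combine farthest-point selection (Lemma 11) with nearly dimension-free sampling (Section 4).

## 2. Proof of Theorem 1

If the intersection has volume zero, apply Helly's theorem to the interiors of the sets. If it has infinite volume, there is nothing to prove. Otherwise, apply an affine map so that $B$ is the largest-volume ellipsoid in its closure. John's theorem gives finitely many unit contact points $u_i$ and weights $c_i>0$ with
$$\sum c_iu_i=0,\qquad \sum c_iu_iu_i^T=\mathrm{Id},\qquad \sum c_i=d .$$

Put $s_i(x)=1-\langle u_i,x\rangle$. The point $u_i$ lies on the boundary of some member of the family. That member contains the interior of $B$, so it lies in $\{s_i\ge0\}$. It therefore suffices to select $2d$ of these halfspaces. Their full intersection $K$ is a bounded polytope containing $B$.

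**The selection.** Start with $f_0=0$. For $t=1,\dots,d$, do the following.

1. Let $b_t\in\operatorname{int}K$ be the barycenter of the probability density proportional to $e^{f_{t-1}}$ on $K$.
2. Choose $i_t$ so that $u_{i_t}/s_{i_t}(b_t)$ is farthest from $\operatorname{span}(u_{i_1},\dots,u_{i_{t-1}})$.
3. Put $y_t=s_{i_t}/s_{i_t}(b_t)$ and $f_t=f_{t-1}+y_t/2$.

**The determinant is large.** Let $P_t$ be the orthogonal projection onto the orthogonal complement of the span in step 2. Then
$$\sum c_i|P_tu_i|\ge\sum c_i|P_tu_i|^2\ge d-t+1,\qquad \sum c_is_i(b_t)=d .$$
So the distance attained in step 2 is at least $(d-t+1)/d$. The affine map $(y_1,\dots,y_d)$ therefore has determinant at least $d!/d^d$ in absolute value.

**The function $f_d$ is small on $K$.** Under the density of step 1, $y_t$ is a nonnegative random variable with mean 1. It has a log-concave density by Prékopa's theorem. Such a variable has $n$th moment at most $n!$ [11], so $\mathbb E e^{y_t/2}\le2$. By induction,
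$$\int_Ke^{f_d}\le2^d\operatorname{vol}K.$$

Let $f_d$ attain its maximum $M$ on $K$ at $x^*$. Since $f_d$ is affine and nonnegative on $K$, it is at least $M/2$ on $(x^*+K)/2$. Hence $2^{-d}e^{M/2}\le2^d$, which gives $M\le3d$.

**The other $d$ halfspaces.** The gradient of $f_d$ is a nonnegative combination of the $u_i$ with $s_i(x^*)=0$. By Carathéodory's theorem, at most $d$ of these suffice. The corresponding halfspaces imply $f_d\le M$. Together with the $d$ halfspaces already selected, they confine $x$ to the simplex
$$\{y_1,\dots,y_d\ge0,\quad y_1+\dots+y_d\le6d\}.$$
Its volume is at most
$$\frac{(6d)^d}{d!}\cdot\frac{d^d}{d!}\le(6e^2)^d\le45^d .$$
The original intersection has volume at least $\operatorname{vol}B\ge(2/\sqrt d)^d$. ∎

## 3. Theorem 3 implies Theorem 2

Suppose $\operatorname{conv}S\supset B$. For each $\varepsilon\in\{\pm1\}^d$, write $\varepsilon/\sqrt d$ as the barycenter of a finitely supported probability measure on $S$. Let $\mu$ be the average of these measures. It has barycenter 0, and the inequalities of Jensen and Khintchine give $\int|\langle p,x\rangle|\,d\mu\ge|x|/\sqrt{2d}$.

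Take $\nu$ from Theorem 3. Since its barycenter is 0,
$$\max_{p\in\operatorname{supp}\nu}\langle p,x\rangle\ge\tfrac12\int|\langle p,x\rangle|\,d\nu .$$
This proves the bound on $r_d$.

Now take finitely many closed convex sets. By Helly's theorem we may assume that their intersection is nonempty, and that it contains 0. Suppose its diameter is at most $R$, where $R>0$. Then the convex hull of the union of their polars contains $B/(2R)$. Select $2d$ points from this union by the bound just proved. The corresponding sets have their intersection inside $(2R/r_d)B$. Thus $\delta_d\le4/r_d$. ∎

The rest of the paper proves Theorem 3.

## 4. Sampling tools

Put $A=10^4$ and $L=\lceil C_0\log(2d)\rceil$, where $C_0$ is a sufficiently large absolute constant. Put $\sigma=L^{-4}$. Every list of vectors below has $O(d)$ members, and hence at most $e^L$. We use repeatedly that $e^L$ centered Gaussians with standard deviation at most $s$ are all at most $sL/2$ in absolute value, with probability at least $1-1/L$.

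For a finite family $V=(v_j)$, write
$$Z(V)=\sum_j[-v_j,v_j],\qquad \|x\|_V=\sum_j|\langle v_j,x\rangle| .$$
Thus $\|\cdot\|_V$ is the support function of $Z(V)$. Call $V$ *balanced* if $\sum v_j=0$. Norms of rows are Euclidean, and norms of matrices are operator norms.

We use two known theorems.

- **Sparsification** (Reis–Rothvoss [14]). Every finite family $V$ in $\mathbb R^n$ has a nonnegative reweighting $V'$ with $O(n)$ nonzero weights such that $Z(V)\subset Z(V')\subset3Z(V)$.
- **Restricted invertibility** (Bourgain–Tzafriri, in the form of [15]). Suppose a matrix has $m$ columns, norm at most 1, and squared Frobenius norm $\rho$. For $0<\theta<1$, some $\lfloor\theta^2\rho\rfloor$ of its columns form a matrix whose least singular value is at least $(1-\theta)\sqrt{\rho/m}$.

**Definition.** Let $K$ be a symmetric convex set. A family $(v_i)$ is *$(K,\gamma)$-small* if
$$v_i=f_i+\sum_jY_{ji}g_j,$$
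where the $f_i$ lie in a subspace of dimension at most $\gamma$, the rows of $Y$ have norm at most 1, and $Z((g_j))\subset K$.

Smallness passes to subfamilies. Adding two families termwise adds both parameters. Forming linear combinations through a matrix multiplies $K$ by the norm of that matrix. If row $j$ of an expansion has norm at most $\tau_j$, we may take $K=\sum\tau_j[-g_j,g_j]$.

**Lemma 4.** Let $(v_i)$ be $(K,0)$-small. Let $\xi_i$ be independent with $|\xi_i|\le b$, and let $\phi(t)$ be $t$ or $|t|$. Then
$$\mathbb E\sup_{x\in K^\circ}\Big|\sum_i(\xi_i-\mathbb E\xi_i)\,\phi(\langle v_i,x\rangle)\Big|\le8b\sqrt L .$$

*Proof.* By symmetrization and contraction [12], the left side is at most $4b\,\mathbb E\sup_{x\in K^\circ}|\sum\varepsilon_i\langle v_i,x\rangle|$, with independent random signs $\varepsilon_i$. On $K^\circ$ we have $\sum|\langle g_j,x\rangle|\le1$. So this is at most $4b\,\mathbb E\|Y\varepsilon\|_\infty\le8b\sqrt L$. ∎

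The next lemma uses the leverage-score reweighting idea of Cohen et al. [6].

**Lemma 5.** Let $T=(v_i)$ be $(K,\gamma)$-small and let $0<\tau<1$. After deleting at most $\gamma/\tau^2$ members, the family is $(2K+\tau Z(T),0)$-small.

*Proof.* Work in the span of the $f_i$. For $\rho>0$, put $M=\rho\,\mathrm{Id}+\sum e^{z_j}f_jf_j^T$ and minimize $\log\det M-\tau^2\sum z_j$ over $z\le0$. At a minimizer, set
$$\lambda_j=e^{z_j/2},\qquad S_{ji}=\lambda_j\lambda_if_j^TM^{-1}f_i .$$
Then $0\preceq S\preceq\mathrm{Id}$ and $\operatorname{tr}S\le\gamma$. Optimality gives $S_{jj}\le\tau^2$, with equality whenever $\lambda_j<1$.

Delete the indices with $\lambda_j<1$. For every remaining $i$,
$$f_i=\sum_j\lambda_jS_{ji}f_j+\rho M^{-1}f_i,$$
and the last term has norm at most $\sqrt\rho$. Letting $\rho\to0$ along a subsequence gives $f_i=\sum_j\Pi_{ji}f_j$, where $\|\Pi\|\le1$ and the rows of $\Pi$ have norm at most $\tau$. The required expansion is
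$$v_i=\sum_j\Pi_{ji}v_j+\sum_j(Y-Y\Pi)_{ji}g_j .\qquad∎$$

**Lemma 6 (thinning).** Let $V$ be a balanced spanning family whose members carry nonnegative masses. Suppose $T\subset V$ is $(\sigma Z(V),\gamma)$-small and $|T|\ge L^9(\gamma+1)$. Let $p\in[0.01,0.9]$. There are weights $w_j=(1\pm L^{-3})\xi_j$, with $\xi_j=1$ off $T$ and $\xi_j\in\{0,1,1/p\}$ on $T$, such that:

- at least $(0.99-p)|T|$ weights vanish;
- $wV=(w_jv_j)$ is balanced and $\|\cdot\|_{wV}=(1\pm L^{-3})\|\cdot\|_V$;
- the total mass grows by a factor of at most $1+L^{-3}$.

*Proof.* Set $\xi_j=1$ on the members deleted by Lemma 5 with $\tau=\sigma$, and on the $L^8$ heaviest members of $T$. These number at most $|T|/L$. The rest of $T$ is $(3\sigma Z(V),0)$-small. On it, choose independently $\xi_j=1/p$ with probability $p$, and $\xi_j=0$ otherwise.

Lemma 4 and the inequalities of Markov and Chebyshev give an outcome with the stated number of zeros, relative mass change $O(\sigma)$, and
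$$\|\cdot\|_{\xi V}=(1\pm C\sigma\sqrt L)\|\cdot\|_V,\qquad \sum\xi_jv_j\in C\sigma\sqrt L\,Z(V).$$
The last sum then lies in $2C\sigma\sqrt L\,Z(\xi V)$. It can therefore be cancelled by changing each weight by a relative amount $O(L^{-3.5})$. ∎

## 5. The structure of a counterexample

We may assume that the support of $\mu$ spans $\mathbb R^d$. A *configuration* is a family $(m_jp_j)$ with $m_j>0$ and $p_j\in X$, with repetitions allowed. Its *mass* is $\sum m_j$.

Let $Z_\mu=Z((\mu(p)p)_{p\in X})$. Apply sparsification to the vectors $\mu(p)(p,1)\in\mathbb R^{d+1}$. This gives a configuration $G_0$ with $O(d)$ members, mass at most 3, and $Z_\mu\subset Z(G_0)\subset3Z_\mu$.

The negative of its sum equals $\sum_p(3+\theta_p)\mu(p)p$ for some $|\theta_p|\le3$. By Carathéodory's theorem, $d+1$ points represent this vector with mass at most 6. Adding them gives a balanced configuration $G$ with $O(d)$ members, mass at most 9, and $Z(G)\supset Z_\mu$.

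Call a configuration $H$ *admissible* if it is balanced, $|H|\le4|G|$, and $Z(H)\supset Z(G)$. Its *surplus* is $|H|-2d$. Theorem 3 follows, by normalizing the mass, once we refute the following assumption.

> $(*)$ Every admissible configuration of mass at most $L^{4A}$ has positive surplus.

We assume $(*)$ from now on. We first show that it forces admissible configurations of small surplus to resemble a cross-polytope.

In this section $H=(u_j)_{j\le N}$ is admissible, with mass at most $L^A$ and surplus $k\ge1$. The space $E=\{y:\sum y_ju_j=0\}$ has dimension $d+k$.

### 5.1 Pairings

A *pairing* consists of disjoint pairs of indices $(l,l')$, $l\in I$, satisfying the condition below. We call $l$ a *leader* and $l'$ its *partner*. Let $U$ be the set of unpaired indices and put $J=I\cup U$. The condition is
$$|y_{l'}-y_l|\le L^{-5}|y_J|\qquad(y\in E,\ l\in I).$$

The map $y\mapsto y_J$ is then injective on $E$. Let $\tilde E\subset\mathbb R^J$ be its image, let $Q$ be the orthogonal projection onto $\tilde E$, and put $Q^\perp=\mathrm{Id}-Q$. Counting dimensions gives $\operatorname{rank}Q^\perp=(|U|-k)/2$. Put $t=\sum_{l\in I}Q^\perp_{ll}$.

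There are vectors $o^l\in\tilde E$ with $|o^l|\le L^{-5}$ such that $y_{l'}=y_l+\langle o^l,y_J\rangle$ on $E$. Write $\bar u_l=u_l+u_{l'}$ for $l\in I$, and $\bar u_j=u_j$ for $j\in U$. Then
$$\sum_{j\in J}z_j\bar u_j=-\sum_{l\in I}\langle o^l,z\rangle u_{l'}\qquad(z\in\tilde E).\tag{1}$$

Define
$$\lambda_l=1+o^l_l,\qquad s_l=u_l+\lambda_lu_{l'},\qquad \Delta_l(w)=w_{l'}-\lambda_lw_l .$$
Taking $z=Qe_i$ in (1) gives, for $i\in I$,
$$s_i=\sum_{j\in J}Q^\perp_{ji}\bar u_j-\sum_{l\ne i}o^l_i\,u_{l'}.\tag{2}$$

The next lemma says that few pairs can carry unequal weights, because otherwise most of those pairs could lose a member.

**Lemma 7.** Let $w\in[1,5]^N$. Let $W$ be a configuration of $r\ge0$ vectors and mass at most $L$ such that $(w_ju_j)\cup W$ is balanced. Let $\eta\in[L^{-2A},1]$ and $T\subset I$. Suppose that, for all $l\in T$,
$$|\Delta_l(w)|\ge\eta,\qquad|o^l|\le L^2\eta,\qquad\sum_{i\in T\setminus\{l\}}(o^l_i)^2\le L^{-10}\eta^2 .$$
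Then $|T|\le1.1r+L^{25}(k+t)$.

*Proof.* For $l\in T$ write $w_lu_l+w_{l'}u_{l'}=\alpha_ls_l+\rho_l$. Here $\alpha_l\in[1/2,6]$, and $\rho_l$ is $\Delta_lu_{l'}$ if $\Delta_l>0$ and $|\Delta_l|u_l/\lambda_l$ otherwise. Replace the two vectors of each such pair by $\alpha_ls_l$ and $\rho_l$. Call the resulting balanced family $V$.

The body $Z(V)$ contains a constant multiple of each of the following: the zonotope of the $u_j$ outside these pairs, $Z((s_l)_{l\in T})$, and $\eta Z((u_{l'})_{l\in T})$. In particular, $Z(V)\supset c\eta Z(H)$.

The squared row norms of $(Q^\perp_{ji})_{j\in J,\,i\in T}$ sum to at most $t$. Put the $\bar u_j$ whose rows have norm above $L^{-7}$ into the exceptional subspace. Then (2) and the hypotheses show that $(\alpha_ls_l)_{l\in T}$ is $(CL^{-5}Z(V),L^{14}t)$-small. Here we used $\bar u_l=s_l-o^l_lu_{l'}$ for $l\in T$.

If the conclusion fails, Lemma 6 with $p=0.01$ removes at least $0.98|T|\ge k+r$ of the vectors $\alpha_ls_l$. Each affected pair then uses only one of its members. Collect terms and multiply by $C/\eta$. We obtain an admissible configuration with at most $2d$ members and mass at most $CL^{3A}$, contrary to $(*)$. ∎

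**Lemma 8.** For $\delta\ge L^{-A-10}$, at most $L^{40}(k+t)$ leaders have $|o^l|>\delta$.

*Proof.* Split these leaders into at most $L$ dyadic classes. Consider a class of size $n$ in which $\delta'/2<|o^l|\le\delta'$.

Choose $g\in E$ so that $g_J$ is a standard Gaussian on $\tilde E$, and put $w=3\cdot\mathbf 1+g/L$. Then $\Delta_l(w)$ is Gaussian, with mean $-3o^l_l$ and standard deviation at least $(|o^l|-|o^l_l|)/L$. Put $\eta=\delta'/(8L)$. Whether or not $|o^l_l|\ge\delta'/4$, we get $|\Delta_l(w)|\ge\eta$ with probability at least $1/2$. Fix an outcome with $w\in[1,5]^N$ for which this holds for at least $n/3$ leaders.

Sample these leaders independently at rate $L^{-13}$. By Markov's inequality, a sampled leader satisfies the last hypothesis of Lemma 7, with the sum taken over the sample, with conditional probability at least $1/2$. Hence Lemma 7 applies, with $r=0$, to a set of size at least $L^{-13}n/6$. Thus $n\le6L^{38}(k+t)$. ∎

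**Lemma 9.** There is a pairing with $|U|\le L^{400}k$.

*Proof.* Take a pairing with the most pairs; the empty pairing is allowed. Suppose that $m=|U|>L^{400}k$.

Put $\kappa=L^{-50}$ and $q_i=Q_{ii}$. When $q_i\ge1/4$, put $z^i=Qe_i/q_i$, so that $z^i_i=1$ and $|z^i|^2=1/q_i$. Call $i\in U$ *free* if $q_i\ge1/4$ and
$$z^i_j\le1-\kappa\quad(j\in U\setminus\{i\}),\qquad z^i_j\le0.99\quad(j\in I).$$

*At most $\kappa m$ indices are free.* Suppose otherwise. Let $\beta=L^{-55}$, and let $b^i$ retain the entries of $z^i$ of absolute value at least $\beta$. The matrix with columns $z^i$ has norm at most 4. So each of its rows and columns has at most $16/\beta^2$ retained entries. Hence a proportion $\beta^4/256$ of the free indices have $b^i$ with pairwise disjoint supports.

Sample these indices at rate $\beta^2$. Chernoff's bound gives a set $T$ with $|T|\ge L^{10}k$ such that every row of $(z^i-b^i)_{i\in T}$ has norm at most $\beta\sqrt{10L}$.

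Let $b=\sum_{i\in T}b^i$, extended by $b_{l'}=b_l$. Let $V$ consist of the vectors $v_i=\sum_jb^i_j\bar u_j$ for $i\in T$ and $(1-b_j)u_j$ for $j\notin T$. This family is balanced. Moreover, $Z(V)$ contains both $c\kappa Z(H)$ and $0.01Z((u_{l'})_{l\in I})$. By (1),
$$v_i=-\sum_j(z^i-b^i)_j\,\bar u_j-\sum_l\langle o^l,z^i\rangle u_{l'} .$$
The rows of the last sum have norm at most $4L^{-5}$. So $(v_i)_{i\in T}$ is $(\sigma Z(V),0)$-small.

Apply Lemma 6 with $p=0.9$ and collect the coefficients of the $u_j$. Since $-2\le b_j\le1$ and all weights are at most $1.12$, these coefficients lie in $[0,4]$. They are at least $1/2$ on the vectors occurring in a surviving $v_i$. The resulting balanced configuration therefore has a zonotope containing $c\kappa Z(H)$. It omits $u_i$ whenever $v_i$ was removed, which happens at least $k$ times. Rescaling contradicts $(*)$.

*Most of $U$ can be matched.* A non-free $i\in U$ with $q_i\ge1/4$ is of one of two types. In both cases we use $1/q_i\ge1+(z^i_j)^2$.

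- **(a)** Some leader $j$ has $z^i_j>0.99$. Then $q_i\le0.506$ and $(Q^\perp_{ji})^2\ge1/17$. There are at most $17t$ such indices.
- **(b)** Some $j\in U\setminus\{i\}$ has $z^i_j>1-\kappa$. Then $q_i\le1/2+\kappa$.

Since $\operatorname{tr}Q^\perp\le m/2$, we have $t\le\sum_{i\in U}(q_i-\frac12)$. Consequently
$$t+\sum_{i\in U}(\tfrac12-q_i)_+\le\tfrac12\kappa m+\tfrac15t+\kappa m .$$
Thus $t\le2\kappa m$, and at most $0.15m$ indices of $U$ have $q_i<\frac12-10\kappa$.

So at least $0.8m$ indices $i$ are of type (b) and have $q_i=\frac12+O(\kappa)$. For such an $i$ and its $j$, we have $Q_{ij}\ge\frac12-O(\kappa)$. The inequalities $Q_{ij}^2\le q_iq_j$ and $Q_{ij}^2\le(1-q_i)(1-q_j)$ then give
$$q_j=\tfrac12+O(\kappa),\qquad|Q(e_i-e_j)|=O(\sqrt\kappa).$$
The squared off-diagonal entries in a row of $Q$ sum to at most $1/4$. Hence these pairs $\{i,j\}$ form a matching, of size at least $0.4m$.

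*Enlarging the pairing.* Designate a partner in each new pair. Restricted invertibility gives a set $S$ of at least $cm$ new partners with $|Q^\perp z|\ge|z|/4$ for all $z\in\mathbb R^S$. For $y\in E$ we have $Q^\perp y_J=0$, and therefore $|y_J|\le5|y_{J\setminus S}|$.

It follows that the new pairs with partner in $S$, together with the old pairs with $|o^l|\le L^{-6}$, form a pairing. By Lemma 8, at most $L^{40}(k+t)\le m/L$ old pairs were lost. This contradicts maximality. ∎

Fix a pairing as in Lemma 9, and put
$$D=L^{450}k .$$

### 5.2 Other configurations in these coordinates

In this subsection $W=(v_j)_{j\le n}$ is a configuration, possibly empty, with mass at most $L$ and $Z(W)\subset LZ(H)$.

**Lemma 10.** Let $(\xi,y)$ be a centered Gaussian vector satisfying $\sum\xi_jv_j=\sum y_iu_i$, whose coordinates have standard deviation at most $L$. For $\eta\in[L^{-A},1]$, at most $1.5n+D$ of the differences $y_l-y_{l'}$ have standard deviation at least $\eta$.

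*Proof.* Write $\sum v_j/L=\sum\theta_iu_i$ with $|\theta_i|\le1$. Give $v_j$ the weight $1/L+\xi_j/L^3$, and give $u_i$ the weight $w_i=3-\theta_i-y_i/L^3$. The weighted family is balanced. With probability at least $1-1/L$, the weights on $W$ lie in $(0,1)$ and $w\in[1,5]^N$.

Discard the leaders with $|o^l|>\eta L^{-10}$. By Lemma 8 there are at most $D/2$ of them. For each remaining leader being counted, $\Delta_l(w)$ has standard deviation at least $\eta/(2L^3)$. So $|\Delta_l(w)|\ge\eta/L^4$ with probability $1-O(1/L)$. Fix an outcome in which the weight bounds hold and 90% of these leaders satisfy this inequality. Now apply Lemma 7 with $\eta/L^4$ in place of $\eta$. ∎

Suppose further that $v_j=\sum_iY_{ij}u_i$, where the rows of $Y$ have norm at most $L$. Put $a_{lj}=Y_{lj}-Y_{l'j}$. Fix $\eta\in[4L^{-A},1]$ and $M\ge10$.

Call a leader $l$ *crowded* if $\sum_j\min(a_{lj}^2,\eta^2)>M\eta^2$. Call $(l,j)$ a *spike* if $l$ is not crowded and $|a_{lj}|\ge\eta$. Each leader lies in at most $M$ spikes.

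**Lemma 11.** At most $20n/M+2D$ leaders are crowded. The family
$$v_j+\sum_{l:\ (l,j)\text{ is a spike}}a_{lj}u_{l'}\qquad(j\le n)$$
is $(2\sqrt M\eta\,Z(H),\ 20n/M+L^2D)$-small.

*Proof.* Sample the columns independently at rate $10/M$. By Chebyshev's inequality, a crowded row of $(a_{lj})$ has norm at least $\eta$ on the sample with probability at least $0.8$. Apply Lemma 10 to the sample, with $\xi$ standard Gaussian and $y=Y\xi$. Taking expectations proves the first assertion.

For the second, start from the identity
$$v_j+\sum_la_{lj}u_{l'}=\sum_{i\in J}Y_{ij}\bar u_i.\tag{3}$$
Let $Y_J$ consist of the rows of $Y$ indexed by $J$. Let $S\subset\mathbb R^n$ initially be the orthogonal complement of $\{\xi:Y_J\xi\in\tilde E\}$, so that $\dim S\le D$. Put $b_l=Y_J^To^l$, and note that $|b_l|\le e^L$. Repeatedly adjoin to $S$ the vector $b_l$ farthest from it, until all the distances are at most $\eta$.

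Consider the steps at which the largest distance lies in a dyadic interval $(\rho/2,\rho]$. At the start of these steps, take a standard Gaussian $\xi$ on $S^\perp$, and let $y\in E$ satisfy $y_J=Y_J\xi/(1+\rho)$. Its coordinates have standard deviation at most $L$. For each $b_l$ chosen in these steps, $y_{l'}-y_l$ has standard deviation at least $\rho/(2+2\rho)\ge\eta/4$. By Lemma 10 for the empty configuration, there are at most $D$ such steps.

There are at most $3L$ intervals, so finally $\dim S\le4LD$. Decompose each basis vector $e_j$ along $S\oplus S^\perp$, and apply (1) to the image under $Y_J$ of the second component. This shows that the right side of (3) is $(\eta Z(H),4LD)$-small.

Finally, put the partners of crowded leaders into the exceptional subspace. In each other row of $(a_{lj})$, the non-spike entries have norm at most $\sqrt M\eta$. ∎

**Lemma 12.** Suppose each $j$ is assigned a leader $l(j)$ such that $h_j=a_{l(j)j}$ satisfies $|h_j|\ge\eta$. Suppose no leader is assigned more than $M$ times. Then the family $r_j=v_j+h_ju_{l(j)'}$ is $(2\sqrt M\eta\,Z(H),\ 40n/M+L^3MD)$-small.

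*Proof.* For each $j$ having a spike $(l,j)$ with $l\ne l(j)$, draw one such edge $\{l,l(j)\}$. The resulting multigraph has maximum degree at most $2M$.

A matching of $r$ edges gives $r$ columns on which $2r$ rows of $(a_{lj})$ have norm at least $\eta$. Lemma 10 gives $2r\le1.5r+D$, so $r\le2D$. Hence there are at most $8MD$ edges.

For every other $j$, the vector $r_j$ either equals the vector in Lemma 11 or differs from it by a multiple of the partner of a crowded leader. Enlarge the exceptional subspace by these partners and by the at most $8MD$ remaining differences. ∎

## 6. Two constructions

The first construction makes the mass small but increases the surplus. The second trades mass for surplus. Put $\Lambda=L^{4000}$.

**Proposition 13.** If $H$ is admissible, with mass at most $\Lambda$ and surplus $k$, then there is an admissible configuration with mass at most $L$ and surplus at most $L^{800}k$.

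*Proof.* Use the notation of Section 5 for $H$. Start with $V=G\cup(H/\Lambda)$. In Steps 1 and 2 we apply Lemma 6 to $V$, with $p=1/2$, at most $4L$ times in total. Throughout, $V$ is therefore balanced, has mass at most 11, and satisfies
$$0.9\big(Z(G)+Z(H)/\Lambda\big)\subset Z(V)\subset3Z(H).\tag{4}$$
Over any of these rounds in which a vector is not thinned, its weight changes by a total factor $1\pm O(L^{-2})$.

**Step 1: form clusters.** Put $\eta_1=L^{-10}/\Lambda$. Initially the vectors of $G$ are *active*. While the number $n$ of active vectors is at least $L^{12}D$, do the following.

By (4), each signed sum $\sum\varepsilon_jv_j$ of the active vectors equals $\sum y_i(\varepsilon)u_i$ for some $|y_i(\varepsilon)|\le3$. Put $Y_{ij}=\mathbb E[y_i(\varepsilon)\varepsilon_j]$. Then $v_j=\sum_i Y_{ij}u_i$, and the rows of $Y$ have norm at most 3 by Bessel's inequality.

Apply Lemma 11 with $\eta=\eta_1$ and $M=L^{10}$. For each active $v_j$ having a spike, choose one such spike $(l,j)$. Deactivate $v_j$ and place it in *cluster* $l$, with *head* $h_j=a_{lj}$.

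The remaining active vectors are $(\sigma Z(V),\,20n/L^{10}+L^2D)$-small. If there are at least $n/2$ of them, thin them by Lemma 6. In either case at most $0.51n$ remain active, so there are at most $2L$ rounds.

At the end, also place the copies of $u_l$ and $u_{l'}$ in cluster $l$, with their one-term expansions and the corresponding heads. Heads and expansions are always rescaled along with their vectors. Each cluster has at most $L^{12}$ members, and $\eta_1/2\le|h_j|\le7$. The combined expansion matrix has rows of norm at most $L$.

Fix the vectors $r_j=v_j+h_ju_{l(j)'}$ at their present scale. Lemma 12 with $\eta=L^{-200}\Lambda^{-2}$, together with (4), gives the following fact.

> **(F)** Let $L^{12}\le M\le L^{130}$. Any family obtained from at most $2n$ of the $r_j$ through a matrix of norm at most $L^{14}/\eta_1$ is $(L^{-60}Z(V),\ 80n/M+L^3MD)$-small.

**Step 2: make the heads in each cluster comparable.** In each cluster, fix a member $v_a$ with the largest $|h_a|$, and record this value as $h^*$. Call a member *light* until the first time that $|h_j|\ge L^{-11}h^*$.

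Suppose that there are $n\ge L^{25}D$ light vectors. Write each of them, at its current scale, as
$$v_j=\frac{h_j}{h_a}v_a+\Big(v_j-\frac{h_j}{h_a}v_a\Big).$$
The first terms form a $(2L^{-5}Z(V),0)$-small family, because clusters have at most $L^{12}$ members. In the second terms the heads cancel. They are thus combinations of $r_j$ and $r_a$, and (F) applies with $M=L^{12}$. We can therefore thin the light vectors by Lemma 6.

After at most $2L$ rounds, fewer than $L^{25}D$ light vectors remain. Remove these from their clusters, but keep them in $V$. Within each cluster, the numbers $|h_j|$ now differ by a factor of at most $2L^{11}$.

**Step 3: a concentration estimate.** Split cluster $l$ into two sides according to the sign of the heads. Let $m\ge m'\ge0$ be the sums of $|h_j|$ over the two sides. Number the members of the cluster and put
$$z^l_{ij}=m\Big(\frac{v_i}{h_i}-\frac{v_j}{h_j}\Big)\qquad(i,j\le L^{12}),$$
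with value zero for unused labels. For fixed $(i,j)$, we have $Z((z^l_{ij})_l)\subset L^{24}Z(V)$.

Take any $n\ge L^{262}D$ clusters. For each $(i,j)$, apply (F) with $M=L^{130}$, and then Lemma 5 with $\tau=L^{-52}$. The total number of clusters deleted is at most
$$L^{24}\cdot L^{104}\big(80nL^{-130}+L^{133}D\big)\le n/2 .$$
On the other clusters, each family $(z^l_{ij})_l$ is $(2L^{-28}Z(V),0)$-small.

Repeat this on the deleted clusters. It partitions all but $L^{262}D$ clusters into at most $2L$ layers with this property. Call the clusters in these layers *regular*.

Let $\xi^l_{ij}$ be random variables bounded by 4 in absolute value, whose arrays are independent for different $l$. Summing Lemma 4 over layers and label pairs gives
$$\mathbb E\sup_{\|x\|_V\le1}\Big|\sum_{l\text{ regular}}\ \sum_{i,j}(\xi^l_{ij}-\mathbb E\xi^l_{ij})\,\phi(\langle z^l_{ij},x\rangle)\Big|\le L^{-2}.\tag{5}$$

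**Step 4: keep two vectors in each regular cluster.** Treat these clusters independently. Every draw from a side is made with probability proportional to $|h_j|$. Put $\theta=\min(1,2m'/m)$ and draw $a$ from the heavier side. Then, independently of $a$:

- with probability $\theta$, draw $b$ from the lighter side and put $\beta=m'/\theta$ and $\alpha=m-m'+\beta$;
- otherwise, draw $b$ from the heavier side and put $\alpha=\beta=(m-m')/2$.

Replace the cluster by $\alpha v_a/|h_a|$ and $\beta v_b/|h_b|$. Call the resulting configuration $V'$.

We always have $\alpha,\beta\in[m/4,2m]$. Each old vector has expected coefficient 1, and the sum of the heads in a cluster is unchanged. Thus the change in the sum of the cluster is a centered combination of the $z^l_{ij}$, of the kind in (5) with $\phi(t)=t$.

For a direction $x$, put $\varphi_j=\langle v_j,x\rangle/h_j$ and
$$\Phi_l(x)=\sum_j|h_j||\varphi_j-\varphi_a|-3m|\varphi_a-\varphi_b| .$$
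This is a combination of the $|\langle z^l_{ij},x\rangle|$ with coefficients bounded by 4.

We claim that $\mathbb E\Phi_l(x)\le0$. Let $e_+$ and $e_-$ be the values of $\mathbb E|\varphi_a-\varphi_b|$ when $b$ is drawn from the heavier and the lighter side, respectively. If $m'=0$, set $e_-=e_+$. The triangle inequality gives $e_+\le2e_-$, and we have $m'\le\theta m$. Hence
$$me_++m'e_-\le3m\big(\theta e_-+(1-\theta)e_+\big),$$
which is the claim.

The triangle inequality also gives
$$\sum_j|\langle v_j,x\rangle|\le5m|\varphi_a|+3m|\varphi_b|+\Phi_l(x)\le20\big(\alpha|\varphi_a|+\beta|\varphi_b|\big)+\Phi_l(x).$$
By (5) and Markov's inequality, there is an outcome in which $V'$ has mass at most 44 and
$$(1-1/L)\|\cdot\|_V\le20\|\cdot\|_{V'},\qquad\sum_{v\in V'}v\in L^{-1}Z(V).$$
Changing the weights by factors $1\pm O(1/L)$ makes $V'$ balanced. Multiplying by 30 then makes it admissible, with mass at most $L$.

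Its size is at most
$$2|I|+|U|+\big(L^{12}+L^{25}+L^{274}\big)D\le2d+L^{800}k .\qquad∎$$

**Proposition 14.** Let $H$ be admissible, with mass at most $L$ and surplus $k$. For $\varepsilon\in[L^{-A},1/2]$, there is an admissible configuration with mass at most $L^3/\varepsilon^3$ and surplus at most $\varepsilon L^{450}k$.

*Proof.* Take a pairing from Lemma 9 and retain only the pairs with $|o^l|\le\varepsilon/L$. Let $U'$ be the set of all other indices. By Lemma 8, $m=|U'|\le L^{441}k$.

Consider the vectors $y\in E$ that vanish on the retained leaders. For these, each retained partner coordinate is a linear functional of $y_{U'}$ of norm at most $\varepsilon/L$. We may therefore identify them with a subspace $F\subset\mathbb R^{U'}$. Its dimension $\rho$ is at least $(m+k)/2$.

**Choose indices to protect.** There is a set $T\subset U'$ with $|T|\ge\rho-3\varepsilon m$ such that the restriction map $F\to\mathbb R^T$ has a right inverse of norm at most $2/\varepsilon$. Indeed:

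- If $\varepsilon m\ge1$, apply restricted invertibility to the projection onto $F$, with $\theta=1-\varepsilon$.
- Otherwise, take a largest $\rho\times\rho$ minor of a basis matrix of $F$. By Cramer's rule the right inverse has entries of absolute value at most 1, so its norm is at most $m<1/\varepsilon$.

The columns of this right inverse are linear relations among the $u_j$. They show that $(u_i)_{i\in T}$ is $((2/\varepsilon)Z(H\setminus T),0)$-small.

Sample $T$ at rate $\varepsilon$ and apply Lemma 4 with $b=1/\varepsilon$. We obtain $R\subset T$ with $|R|\le3\varepsilon m$ and
$$Z(H)\subset(L/\varepsilon^2)\,Z\big(H\setminus(T\setminus R)\big).\tag{6}$$
The vectors of $F$ supported on $T\setminus R$ form a subspace $F_0$ of dimension at least $2\rho-m-6\varepsilon m\ge k-6\varepsilon m$.

**Round the other weights.** We use a random walk in the manner of Lovett and Meka [16]. Run standard Brownian motion $y$ in $F_0$, starting from 0. Whenever a coordinate reaches $-1$ or $1/\varepsilon$, freeze it and continue in the subspace of directions that fix all frozen coordinates. Stop when that subspace has dimension at most $\varepsilon m$. At least $k-7\varepsilon m$ coordinates are then frozen.

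Each coordinate is a mean-zero martingale with values in $[-1,1/\varepsilon]$. So the expected number of coordinates frozen at $1/\varepsilon$ is at most $\varepsilon m$, and $\mathbb E|y|^2\le m/\varepsilon$. Before the stop, $|y|^2$ has drift at least $\varepsilon m$. Hence the expected running time is at most $\varepsilon^{-2}$.

With probability at least $0.8$, the running time is at most $10\varepsilon^{-2}$ and at most $10\varepsilon m$ coordinates end at $1/\varepsilon$. Up to time $10\varepsilon^{-2}$, each retained partner coordinate is a continuous martingale with quadratic variation at most $10/L^2$. The probability that any of them reaches absolute value $1/2$ by then is at most $2e^{L-L^2/80}$.

So in some outcome the weights $1+y_j$ lie in $[0,2/\varepsilon]$, are at least $1/2$ outside $T\setminus R$, and vanish at least $k-17\varepsilon m$ times. The weighted family is balanced. By (6), multiplying it by $2L/\varepsilon^2$ makes it admissible. Its mass is then at most $L^3/\varepsilon^3$, and its surplus is at most $17\varepsilon m$. ∎

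## 7. Proof of Theorem 3

Assume $(*)$. Among the admissible configurations of mass at most $\Lambda=L^{4000}$, choose one with the least surplus $k$. Such configurations exist because $G$ is one, and $k\ge1$ by $(*)$.

Proposition 13 gives an admissible configuration with mass at most $L$ and surplus at most $L^{800}k$. Apply Proposition 14 to it with $\varepsilon=L^{-1251}$. The result has mass at most $L^{3756}\le\Lambda$ and surplus at most $k/L<k$. This contradicts the choice of $k$.

Hence $(*)$ is false. There is a balanced configuration with at most $2d$ members and mass at most $L^{4A}$ whose zonotope contains $Z_\mu$. Dividing its coefficients by its mass gives $\nu$. ∎
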